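\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\cP{\mathcal P}
\def\cF{\mathcal F}
\def\cW{\mathcal W}
\def\cD{\mathcal D}
\def\pp{\mathsf p}
\def\la{\langle}
\def\ra{\rangle}
\allowdisplaybreaks

\title{Pathwise uniqueness by noise for the one-dimensional\\ Vlasov--Poisson equation with measure data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
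We prove that an arbitrarily weak random force field, white in time and of H\"older order $\alpha<1/4$ in space, makes the periodic one-dimensional Vlasov--Poisson equation well posed in the space of all probability measures. The interaction may be repulsive or attractive, and no regularity or moments are required of the data. Without noise, uniqueness fails already for electron sheets of constant density. With noise, every initial measure has exactly one strong solution. If the initial measure has no atoms, pathwise uniqueness holds among all measure-valued solutions. The solution is a Lipschitz function of the datum, for a Hilbert norm which metrizes weak convergence, and it is the limit of the $N$-particle system. The proof shows that the noise moves the self-consistent field into its own Cameron--Martin space. The norm is given by an explicit solution of the Kolmogorov equation for the relative motion of two particles.
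\end{abstract}

\section{Introduction}

\subsection{Problem and main result}

This paper is about the well-posedness of the Vlasov--Poisson equation in a random external field,
\begin{equation}\label{VP}
df+v\,\partial_xf\,dt+F[f]\,\partial_vf\,dt+\sum_{k\in\Z\setminus\{0\}}\sigma_k(x)\,\partial_vf\circ dW^k_t=0 .
\end{equation}
The unknown $f_t$ is a probability measure on $M=\T\times\R$, with $\T=\R/2\pi\Z$. The $W^k$ are independent Brownian motions, and
\begin{equation}\label{F}
F[f](x)=\kappa\int_M K(x-x')\,f(dx',dv'),\qquad K(x)=\frac1\pi\sum_{k\ge1}\frac{\sin kx}{k}.
\end{equation}
Thus $K'=\delta_0-\frac1{2\pi}$ and $|K|\le\frac12$. Also $K(0)=0$, which is the usual convention excluding self-interaction \cite{Ha}. The case $\kappa>0$ describes electrons in a neutralizing background, and $\kappa<0$ describes gravitation. The external field has the modes
\[
\sigma_k(x)=a_k\cos kx,\qquad \sigma_{-k}(x)=a_k\sin kx,\qquad k\ge1 .
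\]

\begin{hypothesis}\label{hyp}
There are $\alpha\in(0,\frac14)$ and $c_0\ge1$ such that $c_0^{-1}\le k^{1/2+\alpha}a_k\le c_0$ for all $k\ge1$.
\end{hypothesis}

For instance $a_k=\varsigma k^{-1/2-\alpha}$, with $\varsigma>0$ as small as we wish.

Without noise, measure solutions exist under a moment condition (Zheng and Majda \cite{ZM}, Hauray \cite{Ha}). Majda, Majda and Zheng \cite{MMZ} showed that they are not unique: an electron sheet can collapse to a point charge, and the continuation is then undetermined. Section \ref{sec:sheet} recalls an example. Uniqueness and the mean-field limit do hold around solutions with bounded spatial density \cite{Ha}. See \cite{Ia} for non-uniqueness in the forced equation.

We call a solution \emph{strong} if it is adapted to the filtration of $W$. We call it \emph{weak} if it is only adapted to some filtration for which $W$ is a Wiener process (Definition \ref{def}). Let $\cP$ be the set of probability measures on $M$.

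\begin{theorem}\label{main}
Assume Hypothesis \ref{hyp}, and let $\kappa\in\R$ and $T>0$.
\begin{enumerate}[\rm(i)]
\item For every $f_0\in\cP$, equation \eqref{VP} has exactly one strong solution on $[0,T]$. Its field $F[f]$ belongs to $L^2(\Omega\times[0,T];H^s(\T))$ for all $s<\frac56-\frac\alpha3$.
\item If $f_0$ has no atoms, every weak solution coincides with the strong solution driven by the same $W$. In particular, pathwise uniqueness holds.
\item There is a Hilbert norm $\|\cdot\|_\Gamma$ on finite signed measures, which metrizes weak convergence on $\cP$, with the following property. For $0<p<2$, any two strong solutions driven by the same $W$ satisfy
\begin{equation}\label{lip}
\E\sup_{t\le T}\|f_t-f'_t\|_\Gamma^p\le C\,\|f_0-f_0'\|_\Gamma^p ,
\end{equation}
where $C$ does not depend on $f_0,f_0'\in\cP$.
\end{enumerate}
\end{theorem}

Part (ii) covers all electron sheets, however singular their density. Its assumption cannot be dropped (Remark \ref{rem:atom}). Theorem \ref{thm:mf} adds that, for every $f_0\in\cP$, the strong solution is the limit of the $N$-particle system as $N\to\infty$.

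Much of the theory of uniqueness by noise in infinite dimension concerns equations $dX=AX\,dt+B(X)\,dt+G\,dW$ in a Hilbert space; see \cite{DF,DFPR} and the recent papers \cite{ABGS,LYL}. Our starting point is the work of Addona, Masiero and Priola \cite{AMP}. They assume that $B$ is H\"older continuous and takes values in the range of $G$, which is called the \emph{structure condition}. Their framework includes second order equations forced in the velocity, and it yields Lipschitz dependence on the initial datum.

A long-standing aim of the subject (see \cite{Fl}) is to reach such conclusions for equations of mathematical physics which lose uniqueness through their own singularities. Equation \eqref{VP} is a basic test case. Its characteristics again form a second order system forced in the velocity. But the force is discontinuous, the noise depends on the position, and the structure condition is false for a general measure.

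The closest earlier result is due to Delarue, Flandoli and Vincenzi \cite{DFV}. They proved that a suitable random field prevents the collapse of finitely many distinct point charges in one dimension, and deduced strong well-posedness of the particle system. Linear kinetic equations with rough forces are treated in \cite{FFPV}. For the two-dimensional Euler equation and related models, spatially rough transport noise gives uniqueness in classes of unbounded functions \cite{CM,GL}. To our knowledge, uniqueness by noise for measure solutions of the Vlasov--Poisson equation itself has not been proved before.

The bound $\alpha<\frac14$ is the one suggested by scaling. The noise separates two particles like $t^{3/(2-2\alpha)}$ and a bounded force separates them like $t^2$, so the noise dominates at short times exactly when $\alpha<\frac14$. This is only a heuristic, and we do not know whether Theorem \ref{main} holds for some $\alpha\ge\frac14$.

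\subsection{Strategy of the proof}

The relative motion of two particles driven by the external field has the generator
\[
L=v\,\partial_x+D(x)\,\partial_v^2,\qquad D(x)\asymp|x|^{2\alpha}.
\]
In the variable $y=\int_0^xD$, the operator $L$ is $D$ times Kolmogorov's operator $v\partial_y+\partial_v^2$. This change of variable comes from Gomez, Lee, Mueller, Neuman and Salins \cite{GLMNS}. It gives explicit test functions, from which we obtain
\begin{equation}\label{intro-est}
\E\int_0^T\!\!\iint|x-x'|^{-r}f_t(dz)f_t(dz')\,dt<\infty,\qquad 0<r<r_*:=\tfrac23(1-\alpha),
\end{equation}
for all the solutions in Theorem \ref{main}.

We have $2\alpha<r_*$ precisely when $\alpha<\frac14$. For $r=2\alpha$, the double integral in \eqref{intro-est} dominates the squared Cameron--Martin norm of $F[f_t]$. So the noise itself produces the structure condition, at almost every time. Girsanov's theorem then gives a weak solution, as in \cite{BFM,GL}. It is applied to a solution of the linear equation, which we build as a conditional law, following Le Jan and Raimond \cite{LR}.

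As in \cite{AMP}, pathwise uniqueness comes from a backward equation whose solution has a controlled second derivative in the direction of the noise. Here the equation is $L\Gamma=-S$, with $S$ a Riesz kernel in $x$. The function $\Gamma$ turns out to be positive definite, and it defines the norm in \eqref{lip}. For the difference $g$ of two solutions, $\|g\|_\Gamma^2$ is dissipated at a rate which controls $\|F[g]\|_\infty^2$. For first order transport, the dissipation of a negative norm by rough noise was exploited in \cite{CM,GGM}. One nonlinear term is absorbed by this dissipation together with \eqref{intro-est}. The other one is cancelled by a Girsanov weight.

\subsection{Plan of the paper}

Section \ref{sec:eq} defines solutions and treats the linear equation. Section \ref{sec:apriori} proves \eqref{intro-est}. In Section \ref{sec:uniq} we prove Theorem \ref{main}, using properties of $\Gamma$ which are established in Section \ref{sec:kolm}. Section \ref{sec:appl} deals with electron sheets and with the particle limit. The Appendix contains the estimates for Kolmogorov's operator.

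\subsection{Notations}

Points of the group $M$ are written $z=(x,v)$. On a circle, $|\cdot|$ is the distance to $0$. A function of $x$ is also regarded as a function on $M$. The set $\cP$ carries the weak topology. For finite signed measures $\mu,\nu$ on $M$ we write
\[
\hat\mu(k,\eta)=\int e^{-i(kx+\eta v)}\mu(dz),\qquad \Psi[\mu,\nu]=\iint\Psi(z-z')\,\mu(dz)\,\nu(dz').
\]
For $0<r<1$ put
\[
I_r(\mu)=\iint|x-x'|^{-r}\,|\mu|(dz)\,|\mu|(dz'),\qquad S_r(x)=\sum_{k\ge1}k^{r-1}\cos kx .
\]
We use two classical facts on the periodic Riesz kernel $S_r$. It is smooth on $\T\setminus\{0\}$, and near $0$ it differs from a positive multiple of $|x|^{-r}$ by a smooth function. Moreover,
\begin{equation}\label{riesz}
\sum_{k\ge1}k^{r-1}|\hat\mu(k,0)|^2=S_r[\mu,\mu]\le CI_r(\mu)\qquad\text{if }I_r(\mu)<\infty .
\end{equation}
Hypothesis \ref{hyp} is in force throughout. The positive constants $c,C$ may change from line to line.

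\section{The equation}\label{sec:eq}

For $n\in\N\cup\{\infty\}$ let $Q_n(x)=\sum_{1\le k\le n}a_k^2\cos kx$ and $Q=Q_\infty$, so that
\[
\sum_{0<|k|\le n}\sigma_k(x)\sigma_k(x')=Q_n(x-x').
\]
Set $D_n=Q(0)-Q_n$ and $L_n=v\partial_x+D_n\partial_v^2$, and write $D,L$ when $n=\infty$. Splitting the sums at $k=1/|x|$ and at $k=1/|x-x'|$ gives
\begin{equation}\label{D}
D(x)\asymp|x|^{2\alpha},\qquad|D(x)-D(x')|\le C|x-x'|^{2\alpha}.
\end{equation}
We have $D_n(x)=\sum_{k\le n}a_k^2(1-\cos kx)+\sum_{k>n}a_k^2$. Hence, uniformly in $n$,
\begin{equation}\label{Dn}
D_n(x)\asymp(|x|+1/n)^{2\alpha}.
\end{equation}

Let $(\Omega,\cF,(\cF_t),\P)$ be a stochastic basis on which $W=(W^k)$ is a cylindrical $(\cF_t)$-Wiener process. Time runs over $[0,T]$ or $[0,\infty)$.

\begin{definition}\label{def}
Let $n\le\infty$, and let $b=b_t(\omega,z)$ be bounded and progressively measurable. A \emph{$(b,n)$-solution} is an adapted process $f$ with continuous paths in $\cP$ such that, for all $\phi\in C_c^\infty(M)$,
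\begin{equation}\label{weak}
d\la f_t,\phi\ra=\Big\la f_t,\,v\partial_x\phi+b_t\partial_v\phi+\frac{Q(0)}2\partial_v^2\phi\Big\ra dt+\sum_{0<|k|\le n}\la f_t,\sigma_k\partial_v\phi\ra\,dW^k_t .
\end{equation}
A \emph{weak solution} of \eqref{VP} is a $(b,\infty)$-solution with $b_t=F[f_t]$ and deterministic $f_0$. The case $b=0$, $n=\infty$ is the \emph{linear equation}. A solution is \emph{strong} if it is adapted to the completed filtration of $W$. It is \emph{diffuse} if the $x$-marginal of $f_t$ has no atoms for a.e.\ $(\omega,t)$.
\end{definition}

Let $\cD$ be the class of functions $\Psi$ on $M$ such that $\partial_x\Psi$ is continuous and $\Psi$, $v\partial_x\Psi$, $\partial_v\Psi$, $\partial_v^2\Psi$ are bounded and continuous.

\begin{lemma}\label{lem:pair}
Let $f$ be a $(b,n)$-solution and $f'$ a $(b',n)$-solution, driven by the same $W$. For $\Psi\in\cD$,
\begin{align}
d\Psi[f,f']={}&\big((L_n\Psi)[f,f']+\partial_v\Psi[bf,f']-\partial_v\Psi[f,b'f']\big)dt\notag\\
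&+\sum_{0<|k|\le n}\big(\partial_v\Psi[\sigma_kf,f']-\partial_v\Psi[f,\sigma_kf']\big)dW^k,\label{pair}
\end{align}
and the last term is a square integrable martingale.
\end{lemma}

\begin{proof}
It\^o's product rule gives an equation for $f\otimes f'$ tested against $\phi(z)\phi'(z')$. Its operator is
\[
v\partial_x+v'\partial_{x'}+b(z)\partial_v+b'(z')\partial_{v'}+\tfrac12Q(0)(\partial_v^2+\partial_{v'}^2)+Q_n(x-x')\partial_v\partial_{v'} .
\]
By density the equation extends to $\chi(v/R)\chi(v'/R)\Psi(z-z')$, where $\chi\in C_c^\infty(\R)$ equals $1$ near $0$. The cutoffs commute with the transport part, which acts on $\Psi(z-z')$ as $(v-v')\partial_x\Psi$. So we may let $R\to\infty$ by bounded convergence. The stochastic integrand has $\ell^2$ norm at most $2Q(0)^{1/2}\|\partial_v\Psi\|_\infty$.
\end{proof}

Let $\cW^n$ be the $\sigma$-field generated by the processes $W^k$ with $|k|\le n$.

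\begin{lemma}\label{lem:cond}
If $f$ is a $(b,\infty)$-solution and $n\le\infty$, then $f^n_t=\E[f_t\,|\,\cW^n]$ is a $(b^n,n)$-solution for some $b^n$ with $\|b^n\|_\infty\le\|b\|_\infty$. It is adapted to the completed filtration of $(W^k)_{|k|\le n}$.
\end{lemma}

\begin{proof}
A regular conditional law of the path $f$ gives a continuous version of $f^n$. It is adapted because the increments of $W$ after time $t$ are independent of $\cF_t$.

Now condition \eqref{weak} on $\cW^n$. The stochastic integrals with $|k|>n$ vanish, and in the others $f$ is replaced by $f^n$. This standard fact is checked by testing against stochastic exponentials of $(W^k)_{|k|\le n}$. For $b^n$, take the conditional expectation of $b$ under the measure $\P(d\omega)\,dt\,f_t(\omega,dz)$, given the product of the predictable $\sigma$-field of $(W^k)_{|k|\le n}$ and the Borel $\sigma$-field of $M$. Then $\E[b_tf_t\,|\,\cW^n]=b^n_tf^n_t$ for a.e.\ $t$.
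\end{proof}

\begin{proposition}\label{prop:lin}
For every $f_0\in\cP$, the linear equation has a strong solution on $[0,\infty)$ such that
\begin{equation}\label{mean}
\E\,\hat f_t(1,0)=e^{-Q(0)t^3/6}\,\hat f_0(1,t).
\end{equation}
\end{proposition}

\begin{proof}
Take $(X_0,V_0)$ with law $f_0$, a Brownian motion $\beta$ and a cylindrical Wiener process $\widetilde W$, all independent. Put
\[
V_t=V_0+Q(0)^{1/2}\beta_t,\qquad X_t=X_0+\int_0^tV_s\,ds .
\]
The vector $e_t=Q(0)^{-1/2}(\sigma_k(X_t))_k$ has norm one in $\ell^2$. By L\'evy's theorem, $dW=e\,d\beta+(I-e\otimes e)\,d\widetilde W$ defines a cylindrical Wiener process, and $dV=\sum_k\sigma_k(X)\,dW^k$. By It\^o's formula, $\delta_{(X_t,V_t)}$ solves the linear equation. Apply Lemma \ref{lem:cond} with $n=\infty$. The left side of \eqref{mean} is $\E e^{-iX_t}$, which gives the formula.
\end{proof}

Since this solution is a measurable function of $W$, it can be realized on every stochastic basis.

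\section{The two-point motion and a priori estimates}\label{sec:apriori}

Let $\ell=2\pi Q(0)$ and $\T_\ell=\R/\ell\Z$. Since $Q_n$ has mean zero, $y_n(x)=\int_0^xD_n$ is an odd $C^1$ homeomorphism of $\T$ onto $\T_\ell$. By \eqref{Dn}, uniformly in $n$,
\begin{equation}\label{y}
|y_n|\le C|x|,\qquad D_n\ge c|y_n|^{\theta_0},\qquad|y_\infty|\asymp|x|^{1+2\alpha},\qquad\text{where }\theta_0:=\frac{2\alpha}{1+2\alpha}.
\end{equation}
The assumption $\alpha<\frac14$ is equivalent to $\theta_0<\frac13$.

Let $\pp_s$ be the centered Gaussian density on $\R$ with variance $2s^3/3$. For $q\in L^1(\T_\ell)$ with mean $\bar q$, define
\[
Uq(y,v)=\int_0^\infty\big(\pp_s*(q-\bar q)\big)(y+sv)\,ds .
\]
If $q$ is even, then $Uq(-y,-v)=Uq(y,v)$. For $0\le\theta<1$ and $j\ge1$, put
\[
w_\theta(y)=|y|^{-\theta},\qquad q_{\theta,j}(y)=\big(j^{-2}+\sin^2(\pi y/\ell)\big)^{-\theta/2}.
\]
The functions $q_{\theta,j}$ are smooth and even. They increase with $j$ and are comparable to $(|y|+1/j)^{-\theta}$. The following lemma is proved in the Appendix.

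\begin{lemma}\label{lem:U}
\begin{enumerate}[\rm(i)]
\item If $q$ is smooth, then $Uq$ and all its derivatives are bounded, and $(v\partial_y+\partial_v^2)Uq=\bar q-q$.
\item If $p>3$ and $q\in L^p$, then $Uq$ and $\partial_vUq$ are continuous and bounded by $C\|q\|_{L^p}$, and $Uq$ vanishes at infinity.
\item Let $q$ be smooth with $|q|\le w_\theta$, where $0\le\theta<1$. If $\theta<\frac23$, then $|Uq|\le C$. If $0\le\lambda\le\theta$ and $\lambda<\frac13$, then $|\partial_vUq(y,v)|\le Cw_{\theta-\lambda}(y)$.
\item Let $q\in L^p$ with $p>3$, and suppose that
\begin{equation}\label{holder}
|q(y+h)-q(y)|\le C|h|^\gamma\big(w_\theta(y)+w_\theta(y+h)\big)
\end{equation}
for some $\gamma,\theta\in(0,1)$. Then
\[
|Uq(y,v+h)+Uq(y,v-h)-2Uq(y,v)|\le Ch^2w_\theta(y).
\]
\item If $\frac23<\theta<1$, then $-C\le Uq_{\theta,j}\le Cj^{\theta-2/3}$ and $Uq_{\theta,j}(0,0)\ge cj^{\theta-2/3}-C$. Moreover, $\sup_jUq_{\theta,j}(y,v)<\infty$ for $(y,v)\ne(0,0)$.
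\end{enumerate}
\end{lemma}

By (i), for smooth $q$,
\begin{equation}\label{test}
\Psi(x,v):=Uq(y_n(x),v)\ \text{ belongs to }\cD,\qquad L_n\Psi=D_n\,\big(\bar q-q(y_n)\big).
\end{equation}

\begin{proposition}\label{prop:apriori}
Let $f$ be a $(b,\infty)$-solution and $f'$ a $(b',\infty)$-solution, driven by the same $W$, with $|b|,|b'|\le B$. Let $\mu_t$ be the image of $f_t\otimes f_t'$ under $(z,z')\mapsto z-z'$.
\begin{enumerate}[\rm(i)]
\item We have $\mu_t(x=0,\,v\ne0)=0$ for a.e.\ $(\omega,t)$. For $0<r<r_*$ and $s<t$,
\begin{equation}\label{apriori}
\E\Big[\int_s^t\!\int_{x\ne0}|x|^{-r}\,d\mu_\tau\,d\tau\,\Big|\,\cF_s\Big]\le C(1+t-s).
\end{equation}
\item If $f_0$ and $f_0'$ are deterministic, then $\E\,\mu_t(\{0\})\le C\mu_0(\{0\})$.
\item If $f$ is strong, then it is diffuse.
\end{enumerate}
The constants depend only on $\alpha,c_0,B$ and $r$.
\end{proposition}

\begin{proof}
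In the first two steps we allow $(b,n)$- and $(b',n)$-solutions with any $n\le\infty$. The constants do not depend on $n$. Fix $A\in\cF_s$ with $\P(A)>0$, and consider the measure $m=\E[\int_s^t\mu_\tau\,d\tau\,|\,A]$, which has mass $t-s$.

\smallskip
\textbf{\textit{Step I.}} Take $\chi\in C_c^\infty(-1,1)$ with $\chi'(0)=1$, and use $\Psi=\delta\chi(x/\delta)\,v/(1+v^2)$ in \eqref{pair}. All terms are $O(\delta)$ except the one containing $v\partial_x\Psi$. This function converges boundedly to $1_{\{x=0\}}v^2/(1+v^2)$ as $\delta\to0$. Hence $m(x=0,\,v\ne0)=0$.

\smallskip
\textbf{\textit{Step II.}} Let $J(\beta)=\int_{x\ne0}w_\beta(y_n)\,dm$. We claim that
\begin{equation}\label{J}
J(\beta)\le C(1+t-s),\qquad0\le\beta<\tfrac23-\theta_0 .
\end{equation}
This is clear for $\beta=0$. Fix $\lambda_0\in(\theta_0,\frac13)$. For $0<\theta<1$, let $\Psi_j$ be the function \eqref{test} with $q=q_{\theta,j}$. It is even, so $\partial_v\Psi_j(0,0)=0$. By Step I and Lemma \ref{lem:U}(iii) with $\lambda=\min\{\theta,\lambda_0\}$,
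\begin{equation}\label{drift}
\int|\partial_v\Psi_j|\,dm=\int_{x\ne0}|\partial_v\Psi_j|\,dm\le CJ\big((\theta-\lambda_0)^+\big).
\end{equation}
If $\theta<\frac23$, the functions $\Psi_j$ are uniformly bounded. Then \eqref{pair} and \eqref{test} give
\begin{equation}\label{boot}
\int D_n\,q_{\theta,j}(y_n)\,dm\le C(1+t-s)+CJ\big((\theta-\lambda_0)^+\big).
\end{equation}
Choose $\theta=\beta+\theta_0$, let $j\to\infty$ and use \eqref{y}. We obtain
\[
J(\beta)\le C(1+t-s)+CJ\big((\beta-(\lambda_0-\theta_0))^+\big).
\]
Since $\lambda_0>\theta_0$, finitely many iterations prove \eqref{J}.

For $n=\infty$ we have $w_\beta(y_\infty)\asymp|x|^{-\beta(1+2\alpha)}$ and $(\frac23-\theta_0)(1+2\alpha)=r_*$. This proves (i).

For $n<\infty$ we have $D_n(0)>0$, while $q_{\theta,j}(0)\to\infty$. So \eqref{boot} forces $m(x=0)=0$. Together with \eqref{J} and \eqref{y}, this gives
\begin{equation}\label{Jn}
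\int|x|^{-\beta}\,dm\le C(1+t-s),\qquad0<\beta<\tfrac23-\theta_0,\quad n<\infty,
\end{equation}
where the integrand is $+\infty$ on $\{x=0\}$.

\smallskip
\textbf{\textit{Step III.}} We prove (ii). Take $n=\infty$, $s=0$ and $A=\Omega$. Choose $\theta\in(\frac23,1)$ with $\theta-\lambda_0<\frac23-\theta_0$. Then $L\Psi_j\le C$, and \eqref{drift} is bounded uniformly in $j$ by \eqref{J}. Therefore
\[
\E\la\mu_t,\Psi_j\ra\le\la\mu_0,\Psi_j\ra+C(1+t).
\]
Divide by $j^{\theta-2/3}$ and let $j\to\infty$. By Lemma \ref{lem:U}(v), the lower limit of the left side is at least $c\,\E\mu_t(\{0\})$. By the same lemma and bounded convergence, the upper limit of the right side is at most $C\mu_0(\{0\})$.

\smallskip
\textbf{\textit{Step IV.}} We prove (iii). Let $f^n$ be as in Lemma \ref{lem:cond}, with $n<\infty$. By \eqref{Jn} applied to the pair $(f^n,f^n)$, the quantity $\E\int_0^tI_\beta(f^n_\tau)\,d\tau$ is bounded uniformly in $n$. Since $f_\tau$ is $\cW^\infty$-measurable, martingale convergence gives $f^n_\tau\to f_\tau$ weakly, a.s., for every $\tau$. The functional $I_\beta$ is lower semicontinuous on $\cP$. Fatou's lemma yields $\E\int_0^tI_\beta(f_\tau)\,d\tau<\infty$, so $f$ is diffuse.
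\end{proof}

\begin{corollary}\label{cor}
\begin{enumerate}[\rm(i)]
\item A weak solution of \eqref{VP} is diffuse if it is strong, or if $f_0$ has no atoms.
\item If $f$ is a diffuse $(b,\infty)$-solution with $|b|\le B$, then for all $0<r<r_*$ and $\lambda>0$,
\[
\E\exp\Big(\lambda\int_0^TI_r(f_t)\,dt\Big)\le C(\alpha,c_0,B,r,\lambda,T).
\]
\end{enumerate}
\end{corollary}

\begin{proof}
(i) Apply Proposition \ref{prop:apriori} with $f'=f$ and $B=|\kappa|/2$. If $f_0$ has no atoms, then $\mu_0(\{0\})=0$. Hence $\mu_t(x=0)=0$ for a.e.\ $(\omega,t)$.

(ii) Take $r<r'<r_*$ and $A_t=\int_0^tI_{r'}(f_s)\,ds$. By \eqref{apriori}, $\E[A_T-A_s\,|\,\cF_s]\le C_1$ for all $s\le T$. Writing $A_T^j$ as an iterated integral gives $\E A_T^j\le j!\,C_1^j$. Thus $\E e^{A_T/(2C_1)}\le2$ (Khasminskii's lemma). Finally, $\lambda|x|^{-r}\le|x|^{-r'}/(2C_1)+C$.
\end{proof}

\section{Pathwise uniqueness for the nonlinear equation}\label{sec:uniq}

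The next proposition is proved in Section \ref{sec:kolm}, using only the previous sections.

\begin{proposition}\label{prop:Gamma}
There are $r_0\in(2\alpha,r_*)$, $\varepsilon\in(0,r_0)$ and an even function $\Gamma\in C_0(M)$, with $\partial_v\Gamma$ bounded and continuous, such that the following holds with $S=S_\varepsilon$.
\begin{enumerate}[\rm(i)]
\item $|\Gamma(x,v+h)+\Gamma(x,v-h)-2\Gamma(x,v)|\le Ch^2|x|^{-r_0}$.
\item For two diffuse solutions and $n=\infty$, formula \eqref{pair} holds with $\Psi=\Gamma$ and with $-S$ in place of $L\Psi$.
\item $\Gamma[\cdot,\cdot]$ is a scalar product on finite signed measures. Its norm $\|\cdot\|_\Gamma$ metrizes weak convergence on $\cP$.
\end{enumerate}
\end{proposition}

We need two estimates for the field. The partial sums of the series in \eqref{F} converge everywhere and are uniformly bounded. So, for every finite signed measure $g$ and every $x$,
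\[
F[g](x)=\frac\kappa\pi\sum_{k\ge1}\frac{\operatorname{Im}\big(e^{ikx}\hat g(k,0)\big)}k .
\]
By the Cauchy--Schwarz inequality and \eqref{riesz},
\begin{equation}\label{Fsup}
\|F[g]\|_\infty^2\le CS[g,g]\qquad\text{if }I_\varepsilon(g)<\infty .
\end{equation}
For $f\in\cP$ and $k\ge1$, put
\[
u^k(f)=\frac{\kappa\operatorname{Im}\hat f(k,0)}{\pi ka_k},\qquad u^{-k}(f)=\frac{\kappa\operatorname{Re}\hat f(k,0)}{\pi ka_k}.
\]
Hypothesis \ref{hyp} and \eqref{riesz} give
\begin{equation}\label{structure}
F[f]=\sum_ku^k(f)\,\sigma_k,\qquad|u(f)|_{\ell^2}^2\le CI_{2\alpha}(f).
\end{equation}
By Corollary \ref{cor}(ii), the right side is integrable in time along a diffuse solution. This is the structure condition.

\begin{proposition}\label{prop:stab}
Estimate \eqref{lip} holds for any two diffuse weak solutions $f,f'$ of \eqref{VP} which are defined on the same stochastic basis and driven by the same $W$.
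\end{proposition}

\begin{proof}
Put $g=f-f'$, $N_t=\|g_t\|_\Gamma^2$ and $u_t=u(f_t)$. By \eqref{apriori}, $I_{r_0}(g_t)<\infty$ for a.e.\ $(\omega,t)$. Apply Proposition \ref{prop:Gamma}(ii) to the pairs formed by $f$ and $f'$. Since $\partial_v\Gamma$ is odd, we get
\[
dN=\big(-S[g,g]+2\partial_v\Gamma\big[F[f]f-F[f']f',\,g\big]\big)dt+\sum_kH^k\,dW^k,
\]
where $H^k=2\partial_v\Gamma[\sigma_kg,g]$. We have $F[f]f-F[f']f'=F[f]g+F[g]f'$. By \eqref{structure}, the contribution of $F[f]g$ is $\sum_ku^kH^k$. Thus, with $\nu=F[g]f'$,
\begin{equation}\label{dN}
dN=\big(-S[g,g]+2\partial_v\Gamma[\nu,g]\big)dt+\sum_kH^k\,(dW^k+u^k\,dt).
\end{equation}

Let $\nu_h$ be the translate of $\nu$ by $(0,h)$. By Proposition \ref{prop:Gamma}(i) and \eqref{Fsup},
\[
\|\nu_h-\nu\|_\Gamma^2\le Ch^2I_{r_0}(\nu)\le Ch^2\,S[g,g]\,I_{r_0}(f').
\]
Moreover $\partial_v\Gamma[\nu,g]=\lim_{h\to0}h^{-1}\Gamma[\nu_h-\nu,g]$. The Cauchy--Schwarz inequality for $\Gamma$ therefore gives
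\begin{equation}\label{key}
2|\partial_v\Gamma[\nu,g]|\le C\big(S[g,g]\,I_{r_0}(f')\,N\big)^{1/2}\le S[g,g]+C_*I_{r_0}(f')\,N .
\end{equation}

Introduce the weight
\[
\Theta_t=\exp\Big(-\int_0^tu\cdot dW-\frac12\int_0^t|u|_{\ell^2}^2\,ds-C_*\int_0^tI_{r_0}(f'_s)\,ds\Big).
\]
The covariation of $\Theta$ and $N$ is $-\Theta\sum_ku^kH^k\,dt$, and it cancels the last drift in \eqref{dN}. By \eqref{key}, $\Theta N$ is a nonnegative continuous local supermartingale. Hence $\P(\sup_t\Theta_tN_t>\lambda)\le N_0/\lambda$ for $\lambda>0$, and so
\begin{equation}\label{super}
\E\sup_{t\le T}(\Theta_tN_t)^\gamma\le\frac{N_0^\gamma}{1-\gamma},\qquad0<\gamma<1 .
\end{equation}

It remains to remove the weight. Let $\mathcal E$ denote the stochastic exponential. For $\lambda>0$,
\[
\Theta_t^{-\lambda}\le\mathcal E_t\Big(2\lambda\int u\cdot dW\Big)^{1/2}\exp\Big(C_\lambda\int_0^T\big(|u|_{\ell^2}^2+I_{r_0}(f'_s)\big)ds\Big).
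\]
By the same maximal inequality, the supremum of the first factor is bounded in $L^{3/2}(\Omega)$. The second factor is bounded in every $L^p(\Omega)$, by \eqref{structure} and Corollary \ref{cor}(ii). So $\sup_t\Theta_t^{-1}$ has moments of all orders, with bounds independent of $f_0$ and $f_0'$. H\"older's inequality and \eqref{super}, with $p/2<\gamma<1$, give \eqref{lip}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first construct a diffuse weak solution. Let $f$ be the solution of the linear equation given by Proposition \ref{prop:lin}. It is diffuse by Proposition \ref{prop:apriori}(iii). By \eqref{structure} and Corollary \ref{cor}(ii), the process $u_t=u(f_t)$ satisfies Novikov's condition. So $\widehat W=W-\int_0^\cdot u\,dt$ is a cylindrical Wiener process on $[0,T]$ under an equivalent probability. By \eqref{structure},
\[
\sum_k\la f,\sigma_k\partial_v\phi\ra\,dW^k=\la f,F[f]\partial_v\phi\ra\,dt+\sum_k\la f,\sigma_k\partial_v\phi\ra\,d\widehat W^k .
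\]
Hence $(f,\widehat W)$ is a diffuse weak solution of \eqref{VP}.

Next we use the Yamada--Watanabe argument (see \cite{Ku} for general state spaces). Take a Wiener process $W$ and two processes $f^1,f^2$, conditionally independent given $W$, such that each pair $(f^i,W)$ has the law of $(f,\widehat W)$. Then $W$ is a Wiener process for the joint filtration. Equation \eqref{weak} and diffuseness depend only on the law of $(f^i,W)$, so both processes are diffuse weak solutions. By Propositions \ref{prop:stab} and \ref{prop:Gamma}(iii), they coincide. Therefore $f^1=\Phi(f_0,W)$ for a map $\Phi(f_0,\cdot)$ which is measurable. Since $f^1_t$ and the past of $W$ are jointly independent of the later increments of $W$, this solution is strong. On any stochastic basis, $\Phi(f_0,W)$ is then a strong solution.

By Corollary \ref{cor}(i), all the solutions mentioned in the theorem are diffuse. So Proposition \ref{prop:stab} gives the uniqueness in (i), as well as (ii) and (iii). Finally, \eqref{riesz} gives $\|F[f]\|^2_{H^{(1+r)/2}}\le CI_r(f)$. This is integrable on $\Omega\times[0,T]$ for $r<r_*$, by \eqref{apriori}, and $(1+r_*)/2=\frac56-\frac\alpha3$.
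\end{proof}

\begin{remark}\label{rem:atom}
If $f_0$ is a Dirac mass, the process $\delta_{(X_t,V_t)}$ in the proof of Proposition \ref{prop:lin} is a weak solution of \eqref{VP}, because $K(0)=0$. It is not diffuse, so it is not strong. Thus Theorem \ref{main}(ii) is false for such data. A point charge can persist only by using randomness which is not contained in $W$, and the strong solution spreads it out at once.
\end{remark}

\section{Analytic results on the associated Kolmogorov equation}\label{sec:kolm}

In this section we solve $L\Gamma=-S$ and prove Proposition \ref{prop:Gamma}.

\subsection{Construction and regularity of the kernel}

Since $\theta_0<\frac13$ and $2\alpha<r_*$, we can choose $\varepsilon>0$ and $\gamma\in(0,2\alpha]$ so small that
\[
\theta:=\frac{2\alpha+\varepsilon}{1+2\alpha}<\frac13,\qquad r_0:=(\theta+\gamma)(1+2\alpha)<r_* .
\]
Let $S=S_\varepsilon$, and define $q$ on $\T_\ell\setminus\{0\}$ and $\Gamma$ on $M$ by
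\[
q(y_\infty(x))=\frac{S(x)}{D(x)},\qquad\Gamma(x,v)=Uq(y_\infty(x),v).
\]
The function $q$ is even, and $\int q\,dy=\int S\,dx=0$. By \eqref{D} and \eqref{y} we have $|q|\le Cw_\theta$. So $q\in L^p$ for some $p>3$. By Lemma \ref{lem:U}(ii), $\Gamma$ is an even function in $C_0(M)$, and $\partial_v\Gamma$ is bounded and continuous.

\begin{proof}[Proof of Proposition \ref{prop:Gamma}(i)]
By Lemma \ref{lem:U}(iv) and \eqref{y}, it suffices to check \eqref{holder} with $\theta+\gamma$ in place of $\theta$. If $|h|>|y|/2$, then $|y|,|y+h|\le3|h|$, and the bound follows from $|q|\le Cw_\theta$.

Let $|h|\le|y|/2$, and write $y=y_\infty(x)$ and $y+h=y_\infty(x')$. On the arc between $x$ and $x'$, the distance to $0$ is comparable to $|x|$. Hence
\[
|x-x'|\le C|h|\,|x|^{-2\alpha}\le C|x|\,|h|/|y| .
\]
Using \eqref{D} and the bound $|S'(x)|\le C|x|^{-1-\varepsilon}$, we obtain
\[
|q(y+h)-q(y)|\le C|x|^{-2\alpha-\varepsilon}\big(|h|/|y|\big)^{2\alpha}\le C|h|^\gamma w_{\theta+\gamma}(y).\qedhere
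\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Gamma}(ii)]
Let $q_j=\pp_{1/j}*q$ and $\Gamma_j(x,v)=Uq_j(y_\infty(x),v)$. By \eqref{test}, $\Gamma_j\in\cD$ and $L\Gamma_j=-D\,q_j(y_\infty)$. Since $q_j\to q$ in $L^p$, Lemma \ref{lem:U}(ii) shows that $\Gamma_j\to\Gamma$ and $\partial_v\Gamma_j\to\partial_v\Gamma$ uniformly.

By \eqref{A2} below, $|q_j|\le Cw_\theta$. Hence $|L\Gamma_j|\le C|x|^{-\varepsilon}$, and $L\Gamma_j\to-S$ pointwise on $\{x\ne0\}$. For diffuse solutions, $\mu_t(x=0)=0$ for a.e.\ $(\omega,t)$, and \eqref{apriori} holds with $r=\varepsilon$. We can thus pass to the limit in \eqref{pair} by dominated convergence.
\end{proof}

\subsection{Positivity of the kernel}

\begin{proof}[Proof of Proposition \ref{prop:Gamma}(iii)]
Write a finite signed measure as $g_0=c_1f_0-c_2f'_0$, with $c_1,c_2\ge0$ and $f_0,f_0'\in\cP$. Let $f,f'$ be the solutions of the linear equation given by Proposition \ref{prop:lin}, driven by the same $W$. They are diffuse. Put $g_t=c_1f_t-c_2f'_t$. By part (ii) and bilinearity,
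\begin{equation}\label{energy}
\Gamma[g_0,g_0]=\E\,\Gamma[g_t,g_t]+\E\int_0^tS[g_s,g_s]\,ds .
\end{equation}
By \eqref{riesz}, $S[g_s,g_s]\ge0$.

\smallskip
\textbf{\textit{Step I: $\Gamma[g_0,g_0]\ge0$.}} Let $\mu_s$ be the measure of Proposition \ref{prop:apriori} for any of the pairs formed by $f$ and $f'$. Put $m_t=t^{-1}\E\int_0^t\mu_s\,ds$ for $t\ge1$.

Given $R,\eta>0$, choose $\psi\in C_b^2(\R)$ with $\psi''\ge1_{[-R,R]}-\eta$. Formula \eqref{pair} with $\Psi=\psi(v)$ gives
\[
\int_{|v|\le R}D\,dm_t\le\frac{2\|\psi\|_\infty}t+\eta\|D\|_\infty .
\]
Since $\eta$ is arbitrary, the left side tends to $0$ as $t\to\infty$. By \eqref{apriori}, we also have $m_t(|x|\le\delta)\le C\delta^{r_0}$. As $D$ is bounded below on $\{|x|>\delta\}$, it follows that $m_t(|v|\le R)\to0$ for every $R$.

Because $\Gamma\in C_0(M)$, the time averages of $\E\,\Gamma[g_t,g_t]$ tend to $0$. This function of $t$ is nonincreasing by \eqref{energy}, so it tends to $0$ itself. Therefore
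\begin{equation}\label{repr}
\Gamma[g_0,g_0]=\E\int_0^\infty S[g_s,g_s]\,ds\ge0 .
\end{equation}

\smallskip
\textbf{\textit{Step II: definiteness.}} Suppose that $\Gamma[g_0,g_0]=0$. By \eqref{repr} and \eqref{riesz}, $\hat g_t(1,0)=0$ for a.e.\ $(\omega,t)$. Taking expectations and using \eqref{mean}, we find
\begin{equation}\label{null}
\hat g_0(1,\eta)=0,\qquad\eta\ge0 .
\end{equation}
This conclusion holds for every finite signed measure on which the quadratic form vanishes. By \eqref{energy} and Step I, $\Gamma[g_t,g_t]=0$ a.s.\ for every $t$. So \eqref{null} also holds for $g_t$.

Let $\chi\in C_c^\infty(0,\infty)$ and $\phi(x,v)=\int e^{-i(x+\eta v)}\chi(\eta)\,d\eta$. This function is rapidly decreasing in $v$ with all its derivatives, so it is admissible in \eqref{weak}. We have just seen that $\la g_t,\phi\ra\equiv0$. Its martingale part vanishes, so $\la g_t,\sigma_k\partial_v\phi\ra=0$ for all $k$ and a.e.\ $t$. By continuity this holds at $t=0$. Since $\chi$ is arbitrary and all $a_k$ are positive,
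\[
\hat g_0(1\pm k,\eta)=0,\qquad k\ge1,\ \eta>0 .
\]
With \eqref{null}, this gives $\hat g_0=0$ on $\Z\times(0,\infty)$. Conjugation and continuity extend the identity to $\Z\times\R$. Hence $g_0=0$.

\smallskip
\textbf{\textit{Step III: the topology.}} Weak convergence in $\cP$ implies convergence in norm, because $\Gamma$ is bounded and continuous. Conversely, let $\|f^j-f\|_\Gamma\to0$ with $f^j,f\in\cP$, and let $\tilde f$ be a vague limit point of $(f^j)$. For every finite signed measure $\nu$ we have $\Gamma*\nu\in C_0(M)$. So $\Gamma[\tilde f-f,\nu]=0$. Taking $\nu=\tilde f-f$ gives $\tilde f=f$. Vague convergence to a probability measure is weak convergence.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{A collapsing electron sheet}\label{sec:sheet}

We recall an example of the kind found in \cite{MMZ}. Let $\kappa>0$, $\varpi=(\kappa/2\pi)^{1/2}$, $t_*=\pi/(2\varpi)$ and $T=2t_*$. Let $\xi$ be uniform on $(-\pi,\pi)$, and let $f_t$ be the law of $(\xi\Lambda(t),\xi\dot\Lambda(t))$, where $0\le\Lambda\le1$. At the point $\xi\Lambda$, the field equals $\varpi^2\xi(1-\Lambda)$ if $\Lambda>0$, and it vanishes if $\Lambda=0$. Hence, for every $t_1\in[t_*,T]$, the $C^1$ function
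\[
\Lambda(t)=\begin{cases}1-\sin\varpi t,&0\le t\le t_*,\\0,&t_*\le t\le t_1,\\1-\cos\varpi(t-t_1),&t_1\le t\le T,\end{cases}
\]
gives a solution of the equation without noise. All these solutions start from the same sheet $v=-\varpi x$, which has constant density. This datum has no atoms. By Theorem \ref{main}(ii), any noise satisfying Hypothesis \ref{hyp} leaves exactly one solution.

\subsection{The particle limit}

Consider the system of $N$ particles
\begin{equation}\label{part}
dX^i=V^i\,dt,\qquad dV^i=\frac\kappa N\sum_{j=1}^NK(X^i-X^j)\,dt+\sum_k\sigma_k(X^i)\,dW^k,
\end{equation}
started from $N$ distinct points of $M$.

This system has weak solutions. Indeed, replace $K$ by continuous odd kernels which are bounded by $\frac12$ and agree with $K$ outside shrinking neighbourhoods of $0$. The coefficients are then continuous, so weak solutions exist, and their laws are tight. Proposition \ref{prop:apriori}, applied to $\delta_{(X^i,V^i)}$ and $\delta_{(X^j,V^j)}$, gives uniformly
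\[
\E\int_0^T1_{\{|X^i-X^j|<\delta\}}\,dt\le C\delta^{r_0},\qquad i\ne j .
\]
So the discontinuity of $K$ is not charged in the limit, and every limit point solves \eqref{part}.

By It\^o's formula, the empirical measure of any solution of \eqref{part} is a weak solution of \eqref{VP}. The next theorem applies to it with $\vartheta_N=1/N$.

\begin{theorem}\label{thm:mf}
Let $(f^N,W^N)$ be weak solutions of \eqref{VP} on $[0,T]$. Suppose that $f_0^N\to f_0$ in $\cP$ and that $\vartheta_N:=\sum_zf_0^N(\{z\})^2\to0$. Let $\Phi(f_0,W^N)$ be the strong solution from $f_0$ driven by $W^N$. Then
\[
\sup_{t\le T}\|f^N_t-\Phi_t(f_0,W^N)\|_\Gamma\to0\qquad\text{in probability.}
\]
\end{theorem}

\begin{proof}
For $\phi\in C_c^\infty(M)$, the drift and the derivative of the bracket of $\la f^N,\phi\ra$ are bounded uniformly in $N$. Take $\phi_R=1-\chi(v/R)$, where $\chi\in C_c^\infty(\R;[0,1])$ equals $1$ near $0$. For $R\ge1$, \eqref{weak} gives
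\[
\E\sup_{t\le T}\la f^N_t,\phi_R\ra\le\la f_0^N,\phi_R\ra+C/R .
\]
So the laws of $f^N$ are tight in $C([0,T];\cP)$, by the criterion of \cite{Ja}. By Skorokhod's theorem, any subsequence has a further subsequence along which we may assume that $(f^N,W^N)\to(f,W)$ a.s. The limit $W$ is a Wiener process for the filtration of $(f,W)$.

Parts (i) and (ii) of Proposition \ref{prop:apriori} give
\[
\E\int_0^T(f^N_t\otimes f^N_t)\big(|x-x'|<\delta\big)\,dt\le C(\delta^{r_0}+\vartheta_N).
\]
The set $\{|x-x'|<\delta\}$ is open, so $f$ satisfies the same bound without $\vartheta_N$. Thus $f$ is diffuse. For a.e.\ $(\omega,t)$, the bounded function $K(x-x')\partial_v\phi(z)$ is then continuous $f_t\otimes f_t$-almost everywhere. Hence the nonlinear term in \eqref{weak} converges. Each stochastic integral converges in probability by \cite[Theorem 2.2]{KP}, since its integrand and its integrator converge uniformly. The tails of the sum over $k$ are uniformly small in $L^2(\Omega)$, because $\sum a_k^2<\infty$.

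So $(f,W)$ is a diffuse weak solution, and $f=\Phi(f_0,W)$ by Proposition \ref{prop:stab}. Since all the $W^N$ have the same law, Lusin's theorem gives $\Phi(f_0,W^N)\to\Phi(f_0,W)$ in probability. The claim follows from Proposition \ref{prop:Gamma}(iii).
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:U}}

Functions on $\T_\ell$ are regarded as periodic functions on $\R$. Put $\zeta_s(y,v)=(\pp_s*(q-\bar q))(y+sv)$, so that
\[
Uq=\int_0^\infty\zeta_s\,ds,\qquad\partial_v^i\zeta_s=s^i\,(\pp_s^{(i)}*q)(y+sv),\quad i\ge1 .
\]
For $s\ge1$, expansion in Fourier series shows that $\zeta_s$ and each of its derivatives are bounded by $Ce^{-cs^3}\|q\|_{L^1}$. Only the range $0<s\le1$ needs an estimate, and we restrict to it below.

For $0\le\theta<1$ and every interval $\mathcal I\subset\R$ containing $y$,
\begin{equation}\label{A1}
\frac1{|\mathcal I|}\int_{\mathcal I}w_\theta\le C\min\big\{w_\theta(y),\,1+|\mathcal I|^{-\theta}\big\}.
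\end{equation}
The second bound is a direct computation. It implies the first when $|\mathcal I|>|y|/2$. Otherwise $w_\theta\le2w_\theta(y)$ on $\mathcal I$.

For $i\le2$, the function $s^{3i/2}|\pp_s^{(i)}|$ is bounded by a constant times a centered Gaussian density of width comparable to $s^{3/2}$. Such a density is a mixture of uniform laws on centered intervals. So \eqref{A1} gives
\begin{equation}\label{A2}
|\pp_s^{(i)}|*w_\theta\le Cs^{-3i/2}\min\big\{w_\theta,\,s^{-3\theta/2}\big\}.
\end{equation}
Splitting $(0,1)$ into dyadic intervals and using \eqref{A1} again, we get for $\varrho>0$ and all $v$
\begin{equation}\label{A3}
\int_0^1s^{\varrho-1}w_\theta(y+sv)\,ds\le C\sum_{j\ge0}2^{-j\varrho}\,2^j\!\int_0^{2^{-j}}\!w_\theta(y+sv)\,ds\le Cw_\theta(y).
\end{equation}

(i) Boundedness is clear. Since $\partial_s\pp_s=s^2\pp_s''$, we have $\partial_s\zeta_s=(v\partial_y+\partial_v^2)\zeta_s$. Integrate this identity over $(0,\infty)$.

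(ii) H\"older's inequality gives $\|\pp_s^{(i)}*q\|_\infty\le Cs^{-3i/2-3/(2p)}\|q\|_{L^p}$. For $p>3$, both $\|\zeta_s\|_\infty$ and $\|\partial_v\zeta_s\|_\infty$ are therefore integrable in $s$. This gives the bounds and the continuity. If $q$ is a trigonometric polynomial, $Uq$ vanishes at infinity by the Riemann--Lebesgue lemma. The general case follows by density.

(iii) By \eqref{A2}, $|\zeta_s|\le Cs^{-3\theta/2}$, which is integrable if $\theta<\frac23$. Also by \eqref{A2},
\[
|\partial_v\zeta_s|\le Cs^{-1/2-3\lambda/2}\,w_{\theta-\lambda}(y+sv).
\]
Apply \eqref{A3} with $\varrho=(1-3\lambda)/2$.

(iv) Since $\int\pp_s''=0$, assumption \eqref{holder} gives
\[
|\pp_s''*q(y)|\le C\int|\pp_s''(h)|\,|h|^\gamma\big(w_\theta(y)+w_\theta(y-h)\big)\,dh\le Cs^{-3+3\gamma/2}\,w_\theta(y),
\]
where the last step is proved as \eqref{A2}. By \eqref{A3} with $\varrho=3\gamma/2$, we obtain $\int_0^\infty|\partial_v^2\zeta_s(y,v)|\,ds\le Cw_\theta(y)$ for all $v$. Taylor's formula and Fubini's theorem conclude the proof.

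(v) The means of the $q_{\theta,j}$ are bounded. So $Uq_{\theta,j}$ differs from
\[
\int_0^1(\pp_s*q_{\theta,j})(y+sv)\,ds
\]
by a quantity which is bounded uniformly in $j,y,v$. The integrand is nonnegative. By \eqref{A2}, it is at most $C\min\{j^\theta,s^{-3\theta/2}\}$, whose integral is at most $Cj^{\theta-2/3}$. At $(0,0)$ the integrand is at least $cj^\theta$ for $s\le j^{-2/3}$. Finally, it is at most $Cw_\theta(y+sv)$, which is integrable in $s$ when $(y,v)\ne(0,0)$. \qed

\end{document}
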